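\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{a4wide}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\nabla}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}

\title[Non-convex solutions of prescribed curvature equations]{Non-convex embedded solutions of prescribed curvature equations}
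\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C42 (Primary) 35J60, 53A10 (Secondary)}
\keywords{curvature equation, Gauss map, Alexandrov theorem, Hopf theorem, gluing}

\begin{document}

\begin{abstract}
We consider closed hypersurfaces in $\R^{n+1}$ whose $\sigma_k$-curvature is a given function of the outer normal. For every $1\le k<n$ we find data, arbitrarily close to a constant in $C^\infty$, which admit any finite number of non-congruent, embedded, non-convex solutions of prescribed genera. Genus zero is allowed, and solutions of genus at least two can coexist with a strictly convex one. In particular, the theorems of Alexandrov and Hopf both fail for surfaces in $\R^3$ whose mean curvature is an almost constant function of the Gauss map.
\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth closed hypersurface $\Sigma\subset\R^{n+1}$, $n\ge2$, with outer unit normal $\nu$ and principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$. Our subject is the prescribed curvature equation
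\begin{align}\label{eq:main}
\sigma_k(\kappa(X))=\psi(\nu(X)),\qquad X\in\Sigma,
\end{align}
in which $\sigma_k$ is the $k$th elementary symmetric polynomial and $\psi>0$ is a smooth function on $\bS^n$. The equation goes back to Alexandrov \cite{A56} and Chern \cite{C59}. For $k=n$ it is the Minkowski problem, and a closed connected solution is convex and unique up to translation. For $k<n$ ellipticity does not require convexity, and one has to ask whether the equation enforces it.

Equation \eqref{eq:main} is the case $p=1$ of the $L_p$ curvature equation
\begin{align*}
\inn{X}{\nu}^{p-1}\sigma_k(\kappa)=\lambda\psi(\nu).
\end{align*}
For $p\ge k+1$ the answer is affirmative. Building on Guan, Ren, and Wang \cite{GRW}, Lee \cite{Lee} showed that for $p>k+1$ there is exactly one star-shaped $k$-convex solution, and that it is strictly convex. He proved the same, up to dilation, for the eigenvalue problem $p=k+1$ with even $\psi$. Mei, Wang, and Weng \cite{MWW} removed the evenness. For smaller $p$, strictly convex solutions with even data were found by Hu and Ivaki \cite{HI} when $1<p<k+1$, and by Guan and Guan \cite{GG} when $p=1$; see also \cite{STW}. These existence theorems do not exclude solutions of other shapes.

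Since \eqref{eq:main} is translation invariant, its natural class of solutions is that of embedded hypersurfaces. In this class there is a good deal of evidence for convexity. If $\psi$ is constant, the solutions are round spheres, by Alexandrov \cite{A62} for $k=1$ and by Ros \cite{Ros} in general; see \cite{Li,YZ} for recent work on immersions. He, Li, Ma, and Ge \cite{HLMG} proved the analogous theorem for anisotropic curvatures of variational type. In $\R^3$, G\'alvez and Mira \cite{GM} extended Hopf's theorem \cite{Hopf}, confirming a conjecture of Alexandrov: if \eqref{eq:main} has a strictly convex solution, then every immersed sphere solving it is a translate of that solution. Bueno, G\'alvez, and Mira \cite{BGM} obtained Alexandrov-type theorems for $k=1$ when $\psi$ has enough reflection symmetries for the method of moving planes. To our knowledge, it has remained open whether every closed embedded solution of \eqref{eq:main} is convex, and whether a solution of genus zero in $\R^3$ is always unique up to translation.

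We answer both questions in the negative. The following terms are used throughout.

\begin{definition}
Let $\Sigma\subset\R^{n+1}$ be a smooth, closed, connected, embedded hypersurface.
\begin{enumerate}[(i)]
\item $\Sigma$ is \emph{$k$-convex} if $\sigma_1(\kappa),\dots,\sigma_k(\kappa)$ are positive everywhere. It is an \emph{ovaloid} if all $\kappa_i$ are positive everywhere.
\item $\Sigma$ has \emph{genus $g$} if it is diffeomorphic to the connected sum of $g$ copies of $\bS^1\times\bS^{n-1}$. For $g=0$ this means $\bS^n$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Let $1\le k<n$, let $g_1,\dots,g_N\ge0$ be integers, and let $\mathcal U$ be a neighborhood of the constant $1$ in $C^\infty(\bS^n)$. There is a positive $\psi\in\mathcal U$ for which \eqref{eq:main} has pairwise non-congruent, smooth, closed, connected, embedded solutions $\Sigma_1,\dots,\Sigma_N$, where $\Sigma_i$ is $k$-convex, is not convex, and has genus $g_i$. If all $g_i\ge2$, then $\psi$ can be chosen so that \eqref{eq:main} is also solved by an ovaloid.
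\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item The range of $k$ is optimal, since the statement is false for $k=n$.
\item The last assertion fails for $n=2$ and genus zero, by \cite{GM}. We do not decide whether it holds in genus one.
\item The construction does not provide even data or star-shaped solutions, and we make no claim about these two classes.
\end{enumerate}
\end{remark}

For surfaces, Theorem \ref{thm:main} and \cite{GM} give the following. It shows that in the theorem of G\'alvez and Mira one can neither omit the ovaloid nor replace genus zero by embeddedness.

\begin{corollary}
Consider the equation $H=\psi(\nu)$ for closed surfaces in $\R^3$. Given $N\ge1$ and $g\ge2$, every $C^\infty$ neighborhood of $1$ contains
\begin{enumerate}[(i)]
\item a function $\psi$ realized by $N$ non-congruent embedded spheres and by no ovaloid;
\item a function $\psi$ realized both by an ovaloid and by an embedded surface of genus $g$.
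\end{enumerate}
\end{corollary}

Each solution consists of many translates of one nearly round ovaloid $K$, joined by small necks. The adjoint of the linearized equation on $K$ has an $(n+1)$-dimensional kernel, spanned by the components of a map $\phi:\bS^n\to\R^{n+1}$. A neck attached at the normal $x$ exerts a force along $\phi(x)$, and the forces on each copy of $K$ must balance. For the round sphere $\phi(x)=x$. The two ends of a neck then exert opposite attractive forces, and no finite configuration is in equilibrium. In general $\phi(x)+\phi(-x)$ need not vanish.

The main point is that this sum can be controlled. Suppose that $K$ is round near a set of directions and is slightly corrugated elsewhere. The leading term of $\phi-x$ in the round region is quadratic in the corrugation and carries the factor $n-k$. It is the velocity and pressure of a Stokes flow on $\bS^n$, driven by a stress that we are free to choose. We use this to prescribe the even part of $\phi$ along arcs, and so to hold a network of long curved chains of ovaloids in equilibrium. In genus zero the network is a tripod with three helical legs.

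The gluing of spheres along balanced graphs originates with Kapouleas \cite{Kap}. We use the matching of Cauchy data developed by Mazzeo, Pacard, and Pollack \cite{MP,MPP}. The closest earlier constructions are the finite chains of spheres of Butscher \cite{But} and Butscher and Mazzeo \cite{BM}, where the prescribed mean curvature or the ambient metric may vary with position. That source of forces is absent from \eqref{eq:main}. We also borrow Nash's decomposition of a tensor into oscillations \cite{Nash} and the duality proof of Runge-type theorems \cite{Lax}. Curves without parallel tangents, of which our networks are made, are familiar from the study of skew loops \cite{GS}.

Section \ref{sec:pre} introduces the map $\phi$. Section \ref{sec:glue} contains the gluing theorem, and Section \ref{sec:force} the construction of the ovaloids. The networks are built in Section \ref{sec:net}, and Section \ref{sec:pf} combines these ingredients.

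\section{Preliminaries}\label{sec:pre}

After a dilation we may replace $\sigma_k$ in \eqref{eq:main} by $H_k=\sigma_k/\binom nk$, and we do so from now on. We fix a H\"older exponent $\alpha\in(0,1)$.

Let $\D$, $\Delta$, and $I$ be the connection, Laplacian, and metric of $\bS^n$, and let $x$ be the position vector. Scalar operators act componentwise on maps into $\R^{n+1}$. For a function $w$ and a symmetric two-tensor $\Xi$, put
\[
Q_w=\D^2w+wI,\qquad Q^*\Xi=\D_i\D_j\Xi_{ij}+\tr\Xi .
\]
These operators are formally adjoint, and $Q_w=0$ for linear $w$. Hence $Q^*\Xi$ is orthogonal to the linear functions. From $\D_i\D_jx=-\delta_{ij}x$ we get
\begin{align}\label{eq:Qx}
Q^*(x\,\Xi)=2\dv\Xi+(\dv\dv\Xi)\,x .
\end{align}
Write a map $W:\bS^n\to\R^{n+1}$ as $W=Z+qx$ with $Z$ tangent. With $\bar\Delta$ denoting the connection Laplacian,
\begin{align}\label{eq:stokes}
(\Delta+n)W=\big(\bar\Delta Z+(n-1)Z+2\D q\big)+\big(\Delta q-2\dv Z\big)x .
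\end{align}
Set $\Xi_W=\frac12(\D_iZ_j+\D_jZ_i)+qI$. If $\dv Z=0$, the Ricci identity shows that $2\dv\Xi_W$ is the first bracket in \eqref{eq:stokes} and that $\dv\dv\Xi_W=\Delta q$. Therefore
\begin{align}\label{eq:stress}
Q^*(x\,\Xi_W)=(\Delta+n)W\qquad\text{if }\dv Z=0 .
\end{align}

Let $K$ be an ovaloid with support function $u$, parametrized by its normal $x\in\bS^n$. The eigenvalues of $R=Q_u$ are the $1/\kappa_i$, and $K$ solves $H_k=\psi_K(\nu)$ with $\psi_K=H_k(R^{-1})$. A variation of $K$ with normal speed $w$ changes $u$ at the rate $w$. Whatever its tangential part, it therefore changes $H_k-\psi_K(\nu)$ at the rate $-\frac knLw$, where
\[
Lw=\tr\big(a(R)Q_w\big),\qquad a(R)=\binom{n-1}{k-1}^{-1}\operatorname{diag}\Big(\kappa_i^2\,\frac{\partial\sigma_k}{\partial\kappa_i}\Big)
\]
in an eigenframe of $R$. On an open set where $u=1$ we have $\psi_K=1$ and $L=\Delta+n$.

Let $\vartheta=\frac{n-k}{n-1}>0$, and let ${}^\circ$ denote the trace-free part of a tensor.

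\begin{lemma}\label{lem:expand}
There are a smooth positive function $m(R)$, defined near $I$ with $m(I)=1$, and a quadratic form $S$ with values in the symmetric matrices, both independent of the orthonormal frame, such that
\begin{align}
m(R)a(R)&=I+(1+\vartheta)(\cof R-I)+S(R-I)+O(|R-I|^3),\label{eq:expand}\\
S(\xi\otimes\xi)&=-\vartheta|\xi|^2(\xi\otimes\xi)^\circ\qquad\text{for all }\xi\in\R^n.\label{eq:S}
\end{align}
\end{lemma}

\begin{proof}
Define $m$ by requiring that $F=ma-I-(1+\vartheta)(\cof R-I)$ be trace-free. Let $R=I+s\,\xi\otimes\xi$ with $|\xi|=1$, and put $\Pi=I-\xi\otimes\xi$. Then $\cof R=I+s\Pi$. The eigenvalues of $a$ are $(1+s)^{-2}$ on $\xi$ and $\vartheta+(1-\vartheta)/(1+s)$ on $\xi^\perp$, so
\[
(1+s)^2a=I+\big((1+\vartheta)s+\vartheta s^2\big)\Pi .
\]
Thus $m=(1+s)^2(1+O(s^2))$ and $F=\vartheta s^2\Pi^\circ+O(s^3)$. Matrices of rank one span the symmetric matrices, so $dF(I)=0$. We take for $S$ the quadratic Taylor term of $F$.
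\end{proof}

\begin{lemma}\label{lem:phi}
For $K$ in a $C^\infty$ neighborhood $\mathcal K$ of the unit sphere, there is a unique $\chi:\bS^n\to\R^{n+1}$ such that $Q^*(\chi\,ma)=0$ and $\chi-x$ is orthogonal to the linear functions. The components of $\phi=m\chi$ form a basis of $\ker L^*$, and $\ker L$ consists of the linear functions. The map $\phi$ depends continuously on $K$ and equals $x$ for the unit sphere.
\end{lemma}

\begin{proof}
The operator $Pv=Q^*(v\,ma)=L^*(mv)$ takes values in the orthogonal complement of the linear functions. Its restriction $P_\perp$ to that complement, from $C^{2,\alpha}$ to $C^{0,\alpha}$, is close to $\Delta+n$ and hence invertible. So $\ker P$ has as a basis the components of
\begin{align}\label{eq:chi}
\chi=x-P_\perp^{-1}Px .
\end{align}
Finally, $L$ has index zero and annihilates the linear functions.
\end{proof}

The \emph{force map} of $K$ is $\Phi(p)=|p|\,\phi(p/|p|)$, with $\Phi(0)=0$. The Lipschitz constant of $\Phi-\mathrm{id}$ tends to zero as $u\to1$. Shrinking $\mathcal K$, we assume that $\Phi$ is a homeomorphism of $\R^{n+1}$ and that $u<3/2$. We let $\Theta$ be the constant multiple of $x/m(R)$ for which
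\begin{align}\label{eq:Theta}
\int_{\bS^n}\inn{c}{\Theta}\,\phi=\frac kn|\bS^{n-1}|\,c\qquad\text{for all }c\in\R^{n+1}.
\end{align}

Finally, let $G$ be the radial harmonic function on $\R^n\setminus\{0\}$ given by $-\log|z|$ if $n=2$ and by $|z|^{2-n}/(n-2)$ otherwise. Let
\[
\mathcal C=\big(C^{2,\alpha}(\bS^{n-1})/\R\big)\times C^{1,\alpha}(\bS^{n-1})
\]
be the space of Cauchy data on $|z|=1$, modulo constants. Every $h\in\mathcal C$ is, in a unique way, the Cauchy datum of
\begin{align}\label{eq:cauchy}
h^+(z)-\inn{\xi}{z}-\gamma G(z)-h^-(z),\qquad \xi\in\R^n,\quad\gamma\in\R,
\end{align}
where $h^+=O(|z|^2)$ is harmonic in $|z|<1$ and $h^-=O(|z|^{1-n})$ is harmonic in $|z|>1$. This is seen by expanding in spherical harmonics. By the Schauder estimates for layer potentials, $|\xi|$, $|\gamma|$, and the $C^{2,\alpha}$ norms of $h^\pm$ are at most $C\|h\|$.

\section{Gluing ovaloids along a graph}\label{sec:glue}

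Let $\cG$ be a finite simple graph without isolated vertices, possibly disconnected. Each edge is taken with both orientations $e$ and $\bar e$, and $E_i$ denotes the set of oriented edges leaving the vertex $i$. By \emph{basic cycles} we mean the fundamental cycles of a fixed spanning forest. Fix $b\in\R^{n+1}$ and an open set $U\subset\bS^n$.

\begin{definition}
A \emph{configuration} consists of an ovaloid $K\in\mathcal K$ with $u=1$ on $U$, together with nonzero vectors $p_e=-p_{\bar e}\in\R^{n+1}$. We require that the directions $x_e=p_e/|p_e|$ lie in $U$, and that those with $e\in E_i$ be distinct for each $i$. The \emph{defect} $\cE$ is the list of vectors
\[
\sum_{e\in E_i}\Phi(p_e)-b\quad(i\text{ a vertex}),\qquad \sum_{e\in \mathfrak c}2x_e\quad(\mathfrak c\text{ a basic cycle}).
\]
If $\cE=0$, there are points $P_i$ with $P_j-P_i=2x_e$ whenever $e$ goes from $i$ to $j$. The configuration is then called \emph{separated} if $|P_i-P_j|\ge3$ for all distinct non-adjacent vertices in the same component.
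\end{definition}

In a separated configuration, adjacent ovaloids $K+P_i$ and $K+P_j$ touch only at $P_i+x_e$. Non-adjacent ovaloids of one component bound disjoint bodies.

\begin{proposition}\label{prop:glue}
Consider a family of configurations depending continuously on $\zeta\in D$, where $D$ is a compact convex subset of a Euclidean space and $K$ varies continuously in $C^\infty$. Assume that for some linear isomorphism $\mathcal A$,
\begin{align}\label{eq:stable}
\zeta-\mathcal A\cE(\zeta)\in\operatorname{int}D\qquad\text{for all }\zeta\in D,
\end{align}
and that every zero of $\cE$ is separated. Then for each small $\theta>0$ there is $\zeta\in D$ such that the equation
\begin{align}\label{eq:Psi}
H_k=\Psi(\nu),\qquad\Psi=\psi_K-\theta\inn{b}{\Theta},\qquad K=K(\zeta),
\end{align}
has, for each component of $\cG$, a smooth, closed, connected, embedded, $k$-convex solution which is not convex. Its genus is the first Betti number of the component. The ratio of its area to that of $K$ tends to the number of vertices of the component as $\theta\to0$.
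\end{proposition}

The pieces will be matched at a small radius $\varrho$. We put
\[
\eta=\frac1{8n},\qquad\theta=\varrho^{n+2\eta},\qquad\mu=\theta\varrho^{2-n}=\varrho^{2+2\eta}.
\]
As $D$ is contractible, we can identify each $x_e^\perp$ isometrically with $\R^n$, continuously in $\zeta$. To each oriented edge we attach a parameter $h_e\in\mathcal C$ with $\|h_e\|\le1$, decomposed as in \eqref{eq:cauchy}. In this section $o(1)$ refers to $\varrho\to0$, and all estimates are uniform in $\zeta$ and $h=(h_e)$.

Each piece carries a positive function $r$ that gives its local scale. We write $|v|_{j,\alpha}$ for the scale-invariant $C^{j,\alpha}$ norm of $v$ on the ball of radius $r/10$ about a given point.

\subsection{The necks}
Fix an edge $e$, and define
\[
\lambda(r)=\big(1+k|p_e|\theta r^{-n}\big)^{1/k},\qquad\omega=r\lambda,\qquad\beta=1-\lambda^{-k}\in(0,1).
\]
Let $\tau$ be the smallest root of $\omega=1$. Then $\tau^{n-k}=(1+o(1))k|p_e|\theta$, and
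\begin{align}\label{eq:tau}
\tau\le C\varrho^{n/(n-1)},\qquad\omega^k\le\varrho^k+(\tau/r)^{n-k}\quad\text{for }\tau\le r\le\varrho .
\end{align}
Define a unit-speed curve $(r(s),\ell(s))$ by $\ddot r=-\omega\omega'$ and $\dot\ell=\omega$, with $r(0)=\tau$ and $\dot r(0)=\ell(0)=0$. Thus $\dot r^2=1-\omega^2$. We stop it on both sides when $r=\varrho$. The model neck is
\[
M=\{y+\ell(s)x_e:\ y\in x_e^\perp,\ |y|=r(s)\},\qquad\nu=\omega\,\frac{y}{|y|}-\dot r\,x_e .
\]
Its principal curvatures are $\lambda$, with multiplicity $n-1$, and $\omega'=\lambda(1-\frac nk\beta)$. Hence $H_k=\lambda^k(1-\beta)=1$.

The neck has diameter $O(\varrho)$ and uniformly bounded geometry at scale $r$. For fixed $\Lambda$, its part $r\le\Lambda\tau$ converges smoothly after dilation by $1/\tau$ to the hypersurface of revolution with $\omega=r^{1-n/k}$. Away from the waist, $\nu$ is close to $x_e$ for $s<0$ and close to $x_{\bar e}$ for $s>0$. We call these the $e$-half and the $\bar e$-half.

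The linearization of $H_k$ on $M$ is $-\frac kn\lambda^{k-1}J$, where
\begin{align*}
Jv&=v_{ss}+\frac{(n-1)B\dot r}{r}v_s+\frac{B}{r^2}\Delta_{\bS^{n-1}}v+\big((\omega')^2+(n-1)B\lambda^2\big)v,\\
B&=\vartheta+(1-\vartheta)\frac{\omega'}{\lambda}=1-\frac{n(k-1)}{k(n-1)}\beta\in\Big[\frac{n-k}{k(n-1)},1\Big].
\end{align*}
On either half, in the variable $t=\log r$,
\begin{align}\label{eq:Jt}
r^2J=\partial_t^2+\big((n-1)B-1\big)\partial_t+B\Delta_{\bS^{n-1}}+O(\omega^2)\partial_t^2+O(\omega^2)\partial_t+O(\omega^2).
\end{align}

\begin{lemma}\label{lem:J}
For some $\delta=\delta(n,k)\in(1,3/2)$, the operator $J$ has a linear right inverse $F\mapsto v$ with
\[
\sup r^{-\delta}|v|_{2,\alpha}\le C\sup r^{2-\delta}|F|_{0,\alpha}.
\]
\end{lemma}

\begin{proof}
Let the supremum on the right be $1$. Denote by $J_j$ the ordinary differential operator induced by $J$ on spherical harmonics of degree $j$. We treat the degrees $j\ge2$ and $j\le1$ separately.

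By \eqref{eq:Jt},
\[
J_2r^\delta=\big[\delta(\delta-1)+B((n-1)\delta-2n)+O(\omega^2)\big]r^{\delta-2}.
\]
Fix $\delta>1$ close to $1$ and then $\Lambda$ large. By \eqref{eq:tau}, $J_2r^\delta\le-cr^{\delta-2}$ for $r\ge\Lambda\tau$. Translations orthogonal to the axis give $J_1\omega=0$, so $J_2\omega=-(n+1)B\omega/r^2$. Moreover, $\omega\ge c(\Lambda)>0$ for $r\le\Lambda\tau$. For a large constant $C_0$, the function $\bar v=r^\delta+C_0\tau^\delta\omega$ is therefore comparable to $r^\delta$ and satisfies $J_2\bar v\le-cr^{\delta-2}$ on all of $M$.

In particular, each $J_j$ with $j\ge2$ obeys the maximum principle. If $F$ has only these degrees, the Fredholm alternative gives a unique solution of the same kind with $v=0$ on $\partial M$. The function $V(s)=\|v(s,\cdot)\|_{L^2(\bS^{n-1})}$ satisfies $J_2V\ge-Cr^{\delta-2}$ where it is positive. Hence $V\le C\bar v$, and the scaled Schauder estimates give the claim.

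For $j\le1$, solve $J_jv=F$ with $v=v_s=0$ at $s=0$. By rescaling, $|v|+r|v_s|\le C\tau^\delta$ for $r\le\Lambda\tau$. For larger $r$ put $V=\max(|v|,|v_t|)$. By \eqref{eq:Jt},
\[
v_{tt}=\big(1-(n-1)B\big)v_t+j(n-1)Bv+O(\omega^2V+r^\delta).
\]
Considering in turn the cases $V=|v|$ and $V=|v_t|$, we get $V_t\le(1+C\omega^2)V+Cr^\delta$ almost everywhere. We may assume $\Lambda$ so large that $1+C\omega^2\le(1+\delta)/2$. Then $V\le Cr^\delta$, and the equation controls the remaining part of the norm.
\end{proof}

\begin{lemma}\label{lem:neck}
For small $\varrho$ there is an embedded $C^{2,\alpha}$ perturbation of $M$ which solves \eqref{eq:Psi}, lies in $|y|\le\varrho$, has diameter $O(\varrho)$, and has a negative principal curvature at its waist. Near the boundary of its $e$-half it is a graph over $y=\varrho z$, whose height in the direction $x_e$ is negative and equals
\begin{align}\label{eq:neck-end}
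\mathrm{const}+\sqrt{1-|y|^2}+\mu\big(|p_e|G(z)+h_e^+(z)+o(1)\big).
\end{align}
Here $o(1)$ is measured in $C^{2,\alpha}(\frac12\le|z|\le1)$. The same holds for $\bar e$.
\end{lemma}

\begin{proof}
Choose a vector field $\tilde\nu$ along $M$, with all derivatives bounded at scale $r$, such that $\inn{\tilde\nu}{\nu}=1$ and $\tilde\nu$ is parallel to the axis for $r\ge2\tau$. We displace $M$ by $v\tilde\nu$ and use the norms
\[
\|v\|=\sup\frac{|v|_{2,\alpha}}{\mu(r/\varrho)^\delta},\qquad\|F\|'=\sup\frac{r^2|F|_{0,\alpha}}{\mu(r/\varrho)^\delta}.
\]
Since $\lambda\ge\lambda^{k/n}\ge c\,\theta^{1/n}/r$ and $\delta>1$,
\begin{align}\label{eq:small}
|v|_{2,\alpha}\le C\varrho^\eta\|v\|\,\lambda r^2 .
\end{align}

Let $\|v\|$ be bounded. The shape operator changes by $O(r^{-2}|v|_{2,\alpha})=o(\lambda)$, and the nonlinear part of this change is $O(r^{-3}|v|_{2,\alpha}^2)$. As $H_k$ is a polynomial of degree $k$ in the shape operator and $\lambda r\le1$, equation \eqref{eq:Psi} takes the form
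\begin{align}\label{eq:neck-eq}
Jv=\mathcal R(v)-\frac nk\lambda^{1-k}\big(\Psi(\nu_v)-1\big),\qquad|\mathcal R(v)|_{0,\alpha}\le\frac{C|v|_{2,\alpha}^2}{\lambda r^4},
\end{align}
with the corresponding bound for differences. By \eqref{eq:small}, both $\|\mathcal R(v)\|'$ and the Lipschitz constant of $\mathcal R$ are $O(\varrho^\eta)$.

The last term of the equation has Lipschitz constant $O(\varrho)$, because it involves only first derivatives. Also $\Psi-1=O(\theta)$ on $U$, and $\nu_v\in U$ outside a region $r\le C\tau$. By \eqref{eq:tau}, the norm of this term is at most
\[
C\varrho^n+C(\tau/\varrho)^{2-\delta}\varrho^{-2\eta}\le C\varrho^n+C\varrho^{\frac1{2n-2}-\frac1{4n}}=o(1).
\]

Let $v_0$ equal $\mu h_e^+(y/\varrho)$ on the $e$-half and $\mu h_{\bar e}^+(y/\varrho)$ on the other half, cut off in $2\tau\le r\le3\tau$ so that it vanishes near the waist. Then $|v_0|_{2,\alpha}\le C\mu(r/\varrho)^2$. Comparing \eqref{eq:Jt} with the Euclidean Laplacian gives
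\[
\|Jv_0\|'\le C\sup(\beta+\omega^2)(r/\varrho)^{2-\delta}=o(1),
\]
since $\beta,\omega\le1$ and both tend to zero on $r\ge c\varrho$ for each $c>0$. Lemma \ref{lem:J} and the contraction principle now give a solution of \eqref{eq:neck-eq} with $\|v-v_0\|=o(1)$.

The height of the $e$-half of $M$ has radial derivative $-\omega/\sqrt{1-\omega^2}$, and $\omega=r+(1+o(1))|p_e|\theta r^{1-n}$ for $r\ge\varrho/2$. The displacement adds $v/|\dot r|$ to the height. This proves \eqref{eq:neck-end}.

For $r\ge2\tau$ we have $|\ell|\ge\int_{r/2}^r\omega\ge\frac38\lambda r^2$, because $\lambda$ decreases. By \eqref{eq:small}, the two graphs stay on opposite sides of the hyperplane $x_e^\perp$. The part $r\le3\tau$ is a $C^2$-small perturbation of $M$ at scale $\tau$. So the neck is embedded, and one curvature at the waist is $(1-\frac nk+o(1))/\tau<0$.
\end{proof}

\subsection{The punctured ovaloids}
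Fix a vertex $i$. For $e\in E_i$ put $y_e=\varrho^{1+2\eta}\xi_e$. Near $x_e$ the ovaloid coincides with the unit sphere, and we parametrize it by
\[
y\mapsto y-y_e+\sqrt{1-|y-y_e|^2}\;x_e,\qquad y\in x_e^\perp,\quad|y|\le2r_* .
\]
Here $r_*>0$ is fixed, and so small that these caps are disjoint and lie in $U$. Let $K_i$ be $K$ with the discs $|y|<\varrho$ removed. We put $r=|y|$ on the caps and $r=2r_*$ elsewhere. Choose a vector field $\tilde\nu$ along $K$, with bounded derivatives, such that $\inn{\tilde\nu}{\nu}=1$ and $\tilde\nu$ is parallel to $x_e$ on $|y|\le r_*$.

\begin{lemma}\label{lem:body}
For small $\varrho$ there are $w\in C^{2,\alpha}(K_i)$ and $c_i\in\R^{n+1}$ such that $|w|+|\D w|+r|\D^2w|\le C\theta r^{1-n}$, and the displacement of $K_i$ by $w\tilde\nu$ satisfies
\begin{align}\label{eq:ci}
H_k-\Psi(\nu_w)=-\theta\inn{c_i}{\Theta(x)},\qquad c_i=\sum_{e\in E_i}(|p_e|+\gamma_e)\phi(x_e)-b+o(1).
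\end{align}
Over $y=\varrho z$, $1\le|z|\le2$, its height in the direction $x_e$ is
\begin{align}\label{eq:body-end}
\mathrm{const}+\sqrt{1-|y|^2}+\mu\big(\inn{\xi_e}{z}+(|p_e|+\gamma_e)G(z)+h_e^-(z)+o(1)\big),
\end{align}
with $o(1)$ measured in $C^{2,\alpha}$.
\end{lemma}

\begin{proof}
Write $[w]=|w|+|\D w|+r|\D^2w|+r^{1+\alpha}[\D^2w]_\alpha$, the H\"older seminorm being taken on balls of radius $r/10$. We begin with the linear problem.

Let $|F|_{0,\alpha}\le r^{\eta-n}$ on $K_i$. Extend $F$ into the discs by reflection and a cutoff at scale $\varrho$. The extension is bounded in $L^1$. By Lemma \ref{lem:phi} and \eqref{eq:Theta}, there are a unique $c\in\R^{n+1}$ and a unique $w$ orthogonal to the linear functions with
\[
\tfrac knLw=F+\inn{c}{\Theta}\quad\text{on }\bS^n .
\]
The generalized Green function of $L$ and its gradient are $O(\operatorname{dist}^{1-n})$, uniformly over our compact family of operators. Since $0<\eta<n-1$, convolution gives $|w|+|\D w|\le Cr^{1+\eta-n}$. We apply the scaled Schauder estimate near each point $x_0$ to $w-w(x_0)$, and obtain
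\begin{align}\label{eq:lin}
|c|\le C,\qquad[w]\le Cr^{1+\eta-n}.
\end{align}

Let $w_0=\theta(|p_e|+\gamma_e)G(y)+\mu h_e^-(y/\varrho)$ on each cap, cut off in $r_*\le|y|\le2r_*$. Then $[w_0]\le C\theta r^{1-n}$. On the caps $L=\Delta_y+O(r^2)\partial^2+O(r)\partial+n$, so $|Lw_0|_{0,\alpha}\le C\theta r^{1-n}$ as well.

If $[w]\le C\theta r^{1-n}$, the two-jet of $w$ is $O(\theta r^{-n})=O(\varrho^{2\eta})$. Taylor's formula gives
\[
H_k-\Psi(\nu_w)=-\tfrac knLw+\theta\inn{b}{\Theta}+\mathcal R(w),\qquad|\mathcal R(w)|_{0,\alpha}\le C\theta^2r^{-2n}\le C\varrho^\eta\,\theta r^{\eta-n},
\]
and $|\mathcal R(w)-\mathcal R(w')|_{0,\alpha}\le C\varrho^{2\eta}r^{\eta-n}\sup(r^{n-1-\eta}[w-w'])$. By \eqref{eq:lin} and the contraction principle, we find $w=w_0+w_1$ and a bounded $c_i$ with $[w_1]\le C\theta r^{1+\eta-n}$ and
\begin{align}\label{eq:body-eq}
\tfrac knLw=\theta\inn{b+c_i}{\Theta}+\mathcal R(w)\quad\text{on }K_i .
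\end{align}

Near a hole the height is $f+w/f$, where $f=\sqrt{1-|y-y_e|^2}$. For $1\le|z|\le2$, the function $w_1$ is constant up to $O(\mu\varrho^\eta)$, and $w/f-w=O(\mu\varrho)$. Also $f=\sqrt{1-|y|^2}+\mu\inn{\xi_e}{z}+o(\mu)$. This proves \eqref{eq:body-end}.

Finally, multiply \eqref{eq:body-eq} by $\phi$ and integrate over $K_i$ with respect to the measure of $\bS^n$. By \eqref{eq:Theta}, the right side gives $\frac kn|\bS^{n-1}|\theta(b+c_i+o(1))$. Since $L^*\phi=0$, and $L=\Delta+n$ near the holes, Green's formula reduces the left side to boundary terms. The terms containing $w\D\phi$ or $\D w_1$ are $o(\theta)$. So is the contribution of $h_e^-$, which has zero flux. The terms containing $\D G$ give
\[
\frac kn|\bS^{n-1}|\,\theta\Big(\sum_{e\in E_i}(|p_e|+\gamma_e)\phi(x_e)+o(1)\Big),
\]
and \eqref{eq:ci} follows.
\end{proof}

\subsection{Matching the pieces}

\begin{proof}[Proof of Proposition \ref{prop:glue}]
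Let $e$ go from $i$ to $j$. Translate the neck so that the boundary of its $e$-half and the corresponding boundary of the $i$th piece are graphs over the same sphere $|y|=\varrho$, with the same mean height. Attach the $j$th piece to the $\bar e$-half in the same way. The $j$th piece is then translated, relative to the $i$th, by a vector $d_e=2x_e+o(1)$.

Let $\tilde\cE(\zeta,h)$ be the list of the vectors $c_i$ and of the sums of $d_e$ over basic cycles. Let $\mu\,\tilde h_e(\zeta,h)\in\mathcal C$ be the difference of the Cauchy data of \eqref{eq:neck-end} and \eqref{eq:body-end} on $|z|=1$. By \eqref{eq:cauchy} and \eqref{eq:ci},
\begin{align}\label{eq:match}
\tilde h=h+o(1),\qquad\tilde\cE=\cE(\zeta)+O(\|h\|)+o(1).
\end{align}

Let $\mathcal B=\{h:\|h_e\|\le\delta_0\text{ for all }e\}$, with the topology of $C^2\times C^1$. This is a compact convex set. For fixed $\varrho$, the pieces depend continuously in $C^2$ on $(\zeta,h)\in D\times\mathcal B$, provided that the cutoffs and the fields $\tilde\nu$ are chosen continuously. Indeed, along a convergent sequence of parameters the solutions are bounded in $C^{2,\alpha}$. The conditions defining the two right inverses pass to $C^2$ limits. So every subsequential limit is the unique fixed point of the contraction for the limiting parameters.

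By \eqref{eq:stable} and \eqref{eq:match}, if first $\delta_0$ and then $\varrho$ are small, the continuous map
\[
(\zeta,h)\mapsto\big(\zeta-\mathcal A\tilde\cE,\ h-\tilde h\big)
\]
sends $D\times\mathcal B$ into itself. Schauder's theorem gives a fixed point, at which $\tilde\cE=0$ and $\tilde h=0$.

Now every piece solves \eqref{eq:Psi}, and the translations are consistent around all cycles. The pieces of each component fit together into a closed $C^1$ immersed hypersurface. Along a seam all second derivatives agree, except possibly the radial one. The equation is affine in that derivative, with nonzero coefficient because the curvatures there are close to $1$. So the hypersurface is $C^{2,\alpha}$. It is connected, has $H_k>0$, and has points where all $\kappa_i>0$. Hence it is $k$-convex, the equation is elliptic on it, and it is smooth.

It remains to prove embeddedness. By \eqref{eq:match}, $h\to0$ as $\varrho\to0$, and every limit point of $\zeta$ is a zero of $\cE$, hence separated. Each piece is embedded, and for small $\varrho$ different pieces of one component can meet only near a contact point. There the neck lies in $|y|\le\varrho$, and the two adjacent pieces are graphs over $\varrho\le|y|\le r_*$. The height of the $i$th piece in the direction $x_e$ has radial derivative at most
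\[
-|y|+|y_e|+C\theta|y|^{1-n}<0 .
\]
By Lemma \ref{lem:neck}, this graph therefore stays strictly on its own side of the middle hyperplane of the neck. The same holds for the $j$th piece, so the hypersurface is embedded.

The waists show that it is not convex. It is the boundary of an orientable handlebody with one ball for each vertex and one handle for each edge, which gives the genus. The statement on area follows from the two lemmas.
\end{proof}

\section{Ovaloids with prescribed forces}\label{sec:force}

Let $\Gamma\subset\bS^n$ be a finite union of disjoint, compact, embedded analytic arcs with $\Gamma\cap(-\Gamma)=\emptyset$. The even part of a map $W$ is $W^{\rm ev}(x)=\frac12(W(x)+W(-x))$. Let $\mathcal Y$ be the vector space of even parts of the smooth maps $W=Z+qx$ on $\bS^n$ such that
\begin{align}\label{eq:Y}
\dv Z=0\ \text{ on }\bS^n,\qquad(\Delta+n)W=0\ \text{ near }\Gamma\cup(-\Gamma).
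\end{align}

\begin{lemma}\label{lem:CK}
Every analytic map $Y:\Gamma\to\R^{n+1}$ is the restriction of an element of $\mathcal Y$.
\end{lemma}

\begin{proof}
Each arc lies in the interior of an analytic hypersurface $\mathcal S\subset\bS^n$ to which $Y$ extends analytically. Let $e_n$ be the unit normal of $\mathcal S$, completed to an orthonormal frame. By the Cauchy--Kovalevskaya theorem we can solve $(\Delta+n)W=0$ near the arc, with $W=2Y$ on $\mathcal S$ and with any analytic values of $\D_nZ$ and $\D_nq$ on $\mathcal S$.

Put $v=\dv Z$. Both brackets in \eqref{eq:stokes} vanish. Taking the divergence of the first and using the second, we get $\Delta v+2(n+1)v=0$. The first bracket and the Ricci identity also give
\[
\D_nv=\sum_{i<n}\D_i(\D_nZ_i-\D_iZ_n)-2(n-1)Z_n-2\D_nq\qquad\text{on }\mathcal S,
\]
where the sum depends only on the Cauchy data of $Z$. Choose $\D_nZ$ so that $v=0$ on $\mathcal S$, and then $\D_nq$ so that $\D_nv=0$ on $\mathcal S$. By analyticity, $v=0$ near the arc.

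On a contractible neighborhood of the arc, the closed form $\iota_Z\mathrm{vol}$ has a primitive. We cut off this primitive and $q$, and add the results over all arcs. This gives a map satisfying \eqref{eq:Y} which equals $2Y$ on $\Gamma$ and vanishes near $-\Gamma$.
\end{proof}

\begin{proposition}\label{prop:force}
Let $Y_0,\dots,Y_d\in\mathcal Y$, and put $Y^t=Y_0+\sum t_jY_j$ for $t\in\R^d$, $|t|\le1$. There are an open set $U=-U$ containing $\Gamma$ and, for small $\e>0$, ovaloids $K_{\e,t}$ with the following properties. They depend continuously on $t$ in $C^\infty$, their support functions equal $1$ on $U$, and as $\e\to0$,
\[
u\to1\ \text{ in }C^\infty(\bS^n),\qquad\phi(x)+\phi(-x)=2\e\big(Y^t(x)+o(1)\big)\ \text{ on }U,
\]
uniformly in $x$ and $t$.
\end{proposition}

\begin{proof}
Let $Y_j=W_j^{\rm ev}$ as in \eqref{eq:Y}. Choose $U=-U\supset\Gamma$ so that $\overline U$ is a finite union of disjoint smoothly embedded closed balls, near which every $W_j$ solves $(\Delta+n)W_j=0$. The set $\Omega=\bS^n\setminus\overline U$ is connected. For a symmetric tensor $\Xi$ define
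\[
\cW[\Xi]=-\big((\Delta+n)^{-1}Q^*(x\,\Xi)\big)^{\rm ev},
\]
the inverse being taken on the orthogonal complement of the linear functions. Linear functions are odd, so \eqref{eq:Qx} and \eqref{eq:stress} give
\begin{align}\label{eq:W}
\|\cW[\Xi]\|_{C^0}\le C\|\dv\Xi\|_{C^1},\qquad\cW[-\Xi_{W_j}]=Y_j,\qquad\cW[qI]=-(qx)^{\rm ev}.
\end{align}
Fix a tolerance $\delta>0$.

\emph{Step 1: a stress supported in $\Omega$.}
The field $\dv\Xi_{W_j}$ has compact support in $\Omega$ and is orthogonal to all Killing fields of $\bS^n$. Suppose that a distributional vector field on $\Omega$ annihilates $\dv\Xi$ for every symmetric $\Xi\in C_c^\infty(\Omega)$. Then it solves the Killing equation. It is therefore smooth and, as $\Omega$ is connected, the restriction of a Killing field of $\bS^n$. So it annihilates $\dv\Xi_{W_j}$.

By the Hahn--Banach theorem, there are $\Xi_j\in C_c^\infty(\Omega)$ with $\dv(\Xi_j+\Xi_{W_j})$ arbitrarily small in $C^1$. By \eqref{eq:W}, removing the trace of $\Xi_j$ does not change $\cW[\Xi_j]$ on $U$. We thus obtain trace-free tensors $\Xi^t=\Xi_0+\sum t_j\Xi_j$, supported in a fixed compact subset of $\Omega$, with
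\[
|\cW[\Xi^t]-Y^t|<\delta\quad\text{on }U .
\]

\emph{Step 2: corrugations.}
Let $y_1,\dots,y_n$ be stereographic coordinates on $\Omega$, and let $\ell_l$ run through the functions $y_i$ and $y_i\pm y_j$, $i<j$. The tensors $d\ell_l\otimes d\ell_l$ span the symmetric tensors, and their sum is a multiple of $I$ because the coordinates are conformal. Write
\[
-\Xi^t=\sum_lc_l\,(d\ell_l\otimes d\ell_l)^\circ,
\]
with $c_l$ depending linearly and pointwise on $\Xi^t$. Let $\varphi\in C_c^\infty(\Omega)$ equal $1$ on the supports of all $\Xi^t$. The identity persists if each $c_l$ is replaced by $c_l+C\varphi^2=\varphi^2(c_l+C)$, which has a smooth square root for large $C$. By \eqref{eq:S} and $\vartheta>0$, it follows that
\[
\Xi^t=\frac12\sum_lA_l^2\,S(d\ell_l\otimes d\ell_l),
\]
where the $A_l$ are smooth in $(x,t)$ and supported in $\operatorname{supp}\varphi$.

Set $f^t=\Lambda^{-2}\sum A_l\cos(\Lambda\ell_l)$. Then
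\[
Q_{f^t}=-\sum_lA_l\cos(\Lambda\ell_l)\,d\ell_l\otimes d\ell_l+O(\Lambda^{-1}).
\]
The functions $\ell_l$ and $\ell_l\pm\ell_{l'}$, $l\ne l'$, have no critical points. By the Riemann--Lebesgue lemma, $S(Q_{f^t})\to\Xi^t$ weakly-$*$ in $L^\infty$ as $\Lambda\to\infty$, uniformly in $t$. The kernel of $(\Delta+n)^{-1}$ is smooth on $\overline U\times\operatorname{supp}\varphi$. So we can fix $\Lambda$ such that
\[
|\cW[S(Q_{f^t})]-Y^t|<2\delta\quad\text{on }U .
\]

\emph{Step 3: the ovaloids.}
Let $u=1+\sqrt\e f^t$. The tensor $R=Q_u$ is Codazzi, so $\cof R$ is divergence free. By \eqref{eq:Qx} and \eqref{eq:expand},
\[
Px=Q^*(x\,ma)=\e\,Q^*\big(xS(Q_{f^t})\big)+O(\e^{3/2}).
\]
Since $P=\Delta+n+O(\sqrt\e)$, formula \eqref{eq:chi} gives $\chi^{\rm ev}=\e\cW[S(Q_{f^t})]+O(\e^{3/2})$. On $U$ we have $\phi=\chi$. Hence $|\e^{-1}\phi^{\rm ev}-Y^t|<3\delta$ on $U$ for small $\e$.

For $\delta=1/j$, choose $\e_j$ so that this estimate and $\|u-1\|_{C^j}<1/j$ hold for all $\e\le\e_j$, with $\e_j$ decreasing to zero. We use the $j$th family for $\e_{j+1}<\e\le\e_j$.
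\end{proof}

\section{Balanced networks}\label{sec:net}

Fix $g_1,\dots,g_N$. We choose an oriented multigraph $\mathcal N$ with components $\mathcal N_1,\dots,\mathcal N_N$, and call its edges \emph{strands}. Vertices of degree three are \emph{nodes}. A \emph{leg} is a strand starting at a vertex of degree one, and all other strands are \emph{inner}. The components are as follows.
\begin{itemize}
\item If $g_i=0$, then $\mathcal N_i$ consists of three legs ending at one node.
\item If $g_i=1$, it consists of one leg and a loop at the node where the leg ends.
\item If $g_i\ge2$, it is a cyclically oriented cycle through $2g_i-2$ nodes, with $g_i-1$ further strands joining the nodes in pairs.
\end{itemize}
Thus $\mathcal N_i$ has first Betti number $g_i$, and some strand ends at every node. If there are no legs, everything below with the subscript $*$ is to be omitted.

\begin{lemma}\label{lem:net}
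Each $\mathcal N_i$ can be embedded in $\R^{n+1}$, with its strands $\gamma_a:[0,L_a]\to\R^{n+1}$ analytic and of unit speed, so that the tangents $T_a=\gamma_a'$ have the following properties.
\begin{enumerate}[(i)]
\item The three unit tangents pointing away from a node add up to zero.
\item The legs have distinct lengths and are translates of initial segments of a single analytic curve $\gamma_*$, with unit tangent $T_*$.
\item The maps $\pm T_*$ and $\pm T_a$, for all inner strands $a$ of $\mathcal N$, are embeddings into $\bS^n$ with pairwise disjoint images.
\item Components with the same Betti number have different total lengths.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $0<v_1<\dots<v_N<\pi/3$, and put
\[
F(v)=\prod_{i=1}^N\big(1-\cos3(v-v_i)\big),\qquad c(v)=\Big(\sin v,\,-\cos v,\,\int_0^vF,\,0,\dots,0\Big).
\]
Let $\gamma_*$ be $c|_{[0,5\pi/3]}$, parametrized by arclength. Since $c'=(\cos v,\sin v,F(v),0,\dots,0)$, the map $T_*$ is an embedding. Two antipodal values would require $F(v)=F(v+\pi)=0$, which the choice of the $v_i$ excludes.

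If $g_i=0$, put $v_{ij}=v_i+2\pi j/3$ and take the legs $c([0,v_{ij}])-c(v_{ij})$, $j=0,1,2$. As $F(v_{ij})=0$, property (i) holds. The three curves $v\mapsto c(v_{ij}-v)-c(v_{ij})$ differ by rotations through multiples of $2\pi/3$ about the third axis. Their third coordinate decreases strictly, and they avoid that axis for $0<v<2\pi$. So the tripod is embedded. Its length increases with $v_i$. If $g_i=1$, take the leg $c([0,v_i])$.

Place the remaining nodes at distinct points. Choose the directions of the inner strands at all nodes so that (i) holds, and so that they are distinct up to sign and avoid the arcs $\pm T_*$. For $g_i\ge2$ a generic choice will do. For $g_i=1$, if $T$ is the final tangent of the leg, the two directions are $\frac12T\pm\frac{\sqrt3}2T^\perp$ with $T^\perp$ any unit vector orthogonal to $T$. A generic $T^\perp$ works, because by analyticity the arcs $\pm T_*$ meet $\{\inn{x}{T}=\frac12\}$ in a finite set. For each inner strand choose also $n+2$ generic directions whose convex hull has the origin in its interior.

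The complement of the arcs $\pm T_*$ is connected. So is the space of ordered tuples of its points that are distinct up to sign, as one sees by moving one point at a time. A path of such tuples extends to an isotopy which commutes with $x\mapsto-x$ and is compactly supported in that complement. Applying this to short disjoint arcs with marked points, we get smooth arcs $\tilde T_a:[0,1]\to\bS^n$ which satisfy (iii), have the required end values, and pass through the $n+2$ additional directions.

The vectors $\int_0^1\varphi\tilde T_a$, with $\varphi$ smooth and positive, form a dense convex cone in $\R^{n+1}$, and hence all of $\R^{n+1}$. So there is a curve with velocity $\varphi\tilde T_a$ that joins the two nodes of the strand $a$. Adding to $\varphi$ a positive function $\varphi'$ with $\int\varphi'\tilde T_a=0$ increases its length by any desired amount. This gives (iv).

Properties (iii) and (iv) are stable under $C^2$-small perturbations. Since $n+1\ge3$, a small perturbation of the inner strands away from their ends makes each component embedded. Finally, we approximate each inner strand in $C^2$ by a polynomial curve with the same one-jets at its ends, and reparametrize by arclength.
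\end{proof}

Let $\Gamma$ be the union of the images of $T_*$ and of the $T_a$ with $a$ inner. We now assign forces to the strands. On an inner strand put $p_a=T_a$. Put $p_*(s)=se^{\varpi(s)}T_*(s)$, where $\varpi$ is a polynomial chosen so that $|p_*(L_a)|=1$ for every leg $a$. On a leg, $p_a$ is the restriction of $p_*$. Set $b_0=p_*'(0)$, or $b_0=0$ if there are no legs.

By (iii), the formula
\[
Y_0(T_a(s))=\frac{b_0-p_a'(s)}{|p_a(s)|}\qquad(a\text{ inner or }a=*)
\]
defines an analytic map on $\Gamma$. The singularity at $s=0$ for $a=*$ is removable. Extend it to $Y_0\in\mathcal Y$ by Lemma \ref{lem:CK}. We regard elements of $\mathcal Y$ as Lipschitz maps on $\R^{n+1}$, positively homogeneous of degree one.

For a family $Y^t$ as in Proposition \ref{prop:force}, let $p_a^t$ solve
\begin{align}\label{eq:ode}
p'=b_0-Y^t(p),\qquad p(0)=p_a(0).
\end{align}
Then $p_a^0=p_a$. Gronwall's inequality gives $|p_a^t(s)-p_a(s)|\le C|t|s$. Hence, for small $t$,
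\begin{align}\label{eq:lower}
|p_a^t(s)|\ge cs,\qquad T_a^t:=p_a^t/|p_a^t|=T_a+O(|t|).
\end{align}
Let $\cE_0(t)$ be the list of the vectors
\[
\sum_{a\text{ starts at }i}p_a(0)-\sum_{a\text{ ends at }i}p_a^t(L_a)\quad(i\text{ a node}),\qquad\sum_{a\in\mathfrak c}\pm\int_0^{L_a}T_a^t\,ds\quad(\mathfrak c\text{ a basic cycle}),
\]
where the signs record the orientations. Let $d$ be the total number of scalar entries of this list. By Lemma \ref{lem:net}, $\cE_0(0)=0$.

\begin{lemma}\label{lem:nondeg}
There are $Y_1,\dots,Y_d\in\mathcal Y$ for which $\cE_0(t)=t+o(|t|)$.
\end{lemma}

\begin{proof}
The differential $DY_0$ is bounded, and it is continuous away from the origin. Also $p_a(s)\neq0$ for $s>0$. By Gronwall's inequality and dominated convergence, $p_a^t$ is differentiable at $t=0$, uniformly in $s$. Cycles contain only inner strands, so $\cE_0$ is differentiable there too. The variation $\dot p_a$ caused by $\dot Y\in\mathcal Y$ solves
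\[
\dot p_a'+DY_0(p_a)\dot p_a=-|p_a|\,\dot Y(T_a),\qquad\dot p_a(0)=0 .
\]
Thus the variation of $\cE_0$ is given by a continuous linear map of $\dot Y|_\Gamma\in C^0(\Gamma;\R^{n+1})$. We claim that this map is onto $\R^d$.

By (iii), any smooth functions $\dot p_*$ and $\dot p_a$ ($a$ inner) that vanish near $s=0$ arise from some continuous $\dot Y|_\Gamma$. The legs have distinct lengths, so all the values $\dot p_a(L_a)$ can be prescribed. On an inner strand the variation of $\int T_a^t$ is
\[
\int_0^{L_a}\big(\dot p_a-\inn{\dot p_a}{T_a}T_a\big)\,ds .
\]
Since $T_a$ takes two non-parallel values, this integral can be given any value by changing $\dot p_a$ in the interior of the strand. Some strand ends at each node, and each basic cycle has a strand that lies on no other basic cycle. The claim follows.

Analytic maps are dense in $C^0(\Gamma;\R^{n+1})$. By Lemma \ref{lem:CK}, the linear map is therefore onto already on $\mathcal Y$. We take preimages of the standard basis.
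\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:pf}

Apply Proposition \ref{prop:force} to the family $Y^t$ of Lemma \ref{lem:nondeg}. Fix $t_0\in(0,1]$ so small that for $|t|\le t_0$ we have \eqref{eq:lower}, the directions $T_a^t$ lie in a fixed compact subset of $U$, the three directions at each node remain distinct, and
\begin{align}\label{eq:E0}
|\cE_0(t)-t|\le|t|/2 .
\end{align}
In this section $o(1)$ refers to $\e\to0$, and it is uniform in all other parameters.

\emph{The configurations.}
Let $M_a=\lfloor L_a/2\e\rfloor$. Replace each inner strand by a path with edges numbered $0,\dots,M_a$, and each leg by a path with edges numbered $1,\dots,M_a$. Call the resulting graph $\cG$. Its vertices other than the nodes are the initial points of the edges $(a,l)$ with $1\le l\le M_a$.

Put $b=2\e b_0$, and let $D$ be the set of all $\zeta=(t,(c_{a,l}))$ with $|t|\le t_0$ and $c_{a,l}\in\R^{n+1}$, $|c_{a,l}|\le\e^2$, for $1\le l\le M_a$. Given $\zeta$, take $K=K_{\e,t}$ and define
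\begin{align}\label{eq:rec}
p_{a,0}=p_a(0),\qquad\Phi(p_{a,l})+\Phi(-p_{a,l-1})=b+c_{a,l}.
\end{align}
Since $\Phi$ is a homeomorphism, this determines the $p_{a,l}$ as continuous functions of $\zeta$. We assign $p_{a,l}$ to the edge $(a,l)$. The defect at the initial point of that edge is then exactly $c_{a,l}$, for $l\ge1$. This includes the free ends of the legs, where $p_{a,0}=0$.

As long as $p_{a,l-1}$ is bounded and is either zero or has its direction in $U$, Proposition \ref{prop:force} turns \eqref{eq:rec} into
\[
\Phi(p_{a,l})-\Phi(p_{a,l-1})=2\e\big(b_0-Y^t(p_{a,l-1})+o(1)\big).
\]
The Lipschitz constant of $\Phi-\mathrm{id}$ is $o(1)$, so the left side may be replaced by $p_{a,l}-p_{a,l-1}$. This is Euler's scheme for \eqref{eq:ode} with step $2\e$. The discrete Gronwall inequality gives
\[
|p_{a,l}-p_a^t(2\e l)|\le o(1)\,\e l .
\]
By \eqref{eq:lower}, for $l\ge1$ the vector $p_{a,l}$ is nonzero and its direction is $T_a^t(2\e l)+o(1)\in U$. By induction, these estimates hold up to $l=M_a$. The two directions leaving a vertex of degree two are nearly antipodal, and those at a node are distinct. So for small $\e$ we have a continuous family of configurations.

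\emph{The defect.}
Let $\mathcal A$ multiply the cycle entries of $\cE$ by $\e$ and fix the other entries. The entries of $\mathcal A\cE$ at the nodes converge to those of $\cE_0(t)$. Its cycle entries are, up to $o(1)$, Riemann sums for those of $\cE_0(t)$. Therefore
\[
\mathcal A\cE(\zeta)=\big(\cE_0(t)+o(1),\ (c_{a,l})\big).
\]
By \eqref{eq:E0}, condition \eqref{eq:stable} holds for small $\e$. Moreover, $t=o(1)$ at every zero of $\cE$.

\emph{Separation.}
At a zero of $\cE$, the polygon with vertices $\e P_i$ in each component converges uniformly, after translation, to the embedded network of Lemma \ref{lem:net}. The directions of its edges converge uniformly to the $T_a$. Suppose that along a sequence $\e\to0$ there were distinct non-adjacent vertices $i,j$ of one component with $|P_i-P_j|<3$. Along a subsequence, $\e P_i$ and $\e P_j$ tend to the same point of the network. Hence $i$ and $j$ are joined by a simple path of $l\ge2$ edges with $\e l\to0$.

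This path passes through at most one node. By Lemma \ref{lem:net}(i), the directions of its edges are within $o(1)$ of one unit vector, or of two unit vectors that make an angle $\pi/3$. Each edge has length $2$. Projecting onto that vector, or onto the bisector of the two, gives
\[
|P_i-P_j|\ge l\big(\sqrt3-o(1)\big)>3,
\]
a contradiction. So all zeros of $\cE$ are separated for small $\e$.

\emph{Conclusion.}
We may assume that $\mathcal U$ is open and consists of positive functions. Fix $\e$ so small that the above holds and that $\psi_K\in\mathcal U$ for all $K=K_{\e,t}$. By Lemma \ref{lem:net}(iv), we may also assume that components of $\cG$ with the same Betti number have different numbers of vertices.

Now apply Proposition \ref{prop:glue} with $\theta$ small. It gives a function $\psi=\psi_K-\theta\inn{b}{\Theta}\in\mathcal U$ and embedded, $k$-convex, non-convex solutions $\Sigma_1,\dots,\Sigma_N$ of $H_k=\psi(\nu)$, of genera $g_1,\dots,g_N$. Those of equal genus have different areas, so no two are congruent. If all $g_i\ge2$, there are no legs and $b=0$. Then $\psi=\psi_K$, and the ovaloid $K$ solves the same equation. \qed

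\end{document}
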